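\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\title[Holomorphic versus birational equivalence]{Holomorphic versus birational equivalence\\ for real-algebraic CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Poincar\'e showed that a local biholomorphism between pieces of the sphere is a projective transformation. We prove that every minimal, holomorphically nondegenerate real-algebraic CR manifold has a model in a projective manifold with the same extension property. All local biholomorphisms between two such CR manifolds come from birational maps between their models. For generic complete intersections in projective space, of any degree and any positive CR dimension, local biholomorphic equivalence is projective equivalence.
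\end{abstract}

\maketitle

\section{Introduction}

The equivalence problem for real submanifolds of complex space goes back to Poincar\'e \cite{Po}, who also found its first rigidity theorem: a biholomorphism between open pieces of the unit sphere in $\C^2$ extends to an automorphism of $\PP^2$ (see \cite{Ta} for higher dimensions). Webster \cite{We} discovered that a weak form of this statement holds for all Levi nondegenerate real-algebraic hypersurfaces: their local equivalences are algebraic. Baouendi, Ebenfelt and Rothschild \cite{BER} extended this to minimal, holomorphically nondegenerate submanifolds of any codimension. Later work asked whether an algebraic equivalence can still be found under weaker hypotheses. See \cite{BMR,BRZ}, the theorem of Lamel and Mir on deformations \cite{LM}, its extension by Mir \cite{Mi}, and Rond's negative answer for surfaces with a complex tangent \cite{Ro}.

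The algebraic maps given by these theorems are multivalued, and they do not single out a global object that classifies a germ. In this paper we construct such an object, and we show that Poincar\'e's theorem holds for it in its original, single-valued form.

A real-analytic submanifold is \emph{real-algebraic} if it is locally the zero set of real polynomials. We work with generic submanifolds, since a real-algebraic CR submanifold is locally generic in a complex-algebraic one. A generic submanifold is \emph{minimal} at a point if the CR vector fields, their conjugates and their iterated brackets span the complexified tangent space there. It is \emph{holomorphically nondegenerate} if no nonzero germ of a holomorphic vector field is tangent to it.

By a \emph{model} we mean a pair $(X,S)$, where $X$ is a connected projective manifold and $S\subset X$ is a minimal generic submanifold which is a nonempty Zariski open subset of the nonsingular locus of an irreducible real-algebraic set. An \emph{equivalence} of two models is a birational map $X\dashrightarrow X'$ that sends some nonempty open piece of $S$ biholomorphically onto an open piece of $S'$. Our main result is the following.

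\begin{Thm}\label{t:main}
Let $(M,p)\subset\C^N$ be a germ of a minimal, holomorphically nondegenerate real-algebraic generic submanifold. One can associate with it a model $(X,S)$, with $\dim X=N$, and a germ of an algebraic meromorphic map $\kappa\colon(\C^N,p)\dashrightarrow X$, which is a local biholomorphism from $M$ onto $S$ at the points of a dense open subset of $M$, so that the following hold.
\begin{enumerate}
\item[(i)] Every germ of a biholomorphism of $X$ sending a germ of $S$ onto a germ of $S$ extends to an automorphism of $X$ preserving $S$.
\item[(ii)] Let $(M',p')$ be a second such germ, with data $(X',S',\kappa')$. A germ of a biholomorphism $h\colon(\C^N,p)\to(\C^N,p')$ sends $(M,p)$ onto $(M',p')$ if and only if
\[
\kappa'\circ h=g\circ\kappa
\]
for an equivalence of models $g\colon X\dashrightarrow X'$.
\item[(iii)] The map $\kappa$ continues meromorphically along every path in $M$ consisting of minimal points, with finitely many branches at each point. Each branch, together with $(X,S)$, can be taken as the data of the germ of $M$ at that point.
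\end{enumerate}
\end{Thm}

Thus the birational class of $(X,S)$ is a biholomorphic invariant of the germ. If one model is fixed in each class, the maps $g$ in (ii) are automorphisms of $X$. At the points where $\kappa$ is a local biholomorphism onto $S$, the equivalence classes of germs are then exactly the orbits of the group in (i). In general the model is neither a rational image nor a covering of the given manifold.

\begin{Exa}
Let $M=\{(z,w)\in\C^2:|z|^4+|w|=1,\ w\ne0\}$. This is a minimal real-algebraic hypersurface, and most of its local automorphisms are not rational. Its model is the unit sphere in $\PP^2$, and $\kappa=(z^2,\sqrt w)$.
\end{Exa}

Birationality of local equivalences was previously known for special classes. Webster \cite{We} proved it for hypersurfaces under additional hypotheses on the Segre varieties, and used it to classify ellipsoids. Tumanov \cite{Tu} proved it for nondegenerate quadrics. Huckleberry and Zaitsev \cite{HZ} regularized automorphism groups that are already known to act birationally. Isaev and Kaup \cite{IK} obtained birationality and regularization for manifolds whose infinitesimal automorphisms, after complexification, include the translations and the Euler field. Theorem~\ref{t:main} needs only the hypotheses of the algebraicity theorem of \cite{BER}.

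The model can often be computed, and this solves the equivalence problem explicitly for almost all complete intersections. Let $1\le c<N$. Let $P_1,\dots,P_c$ be real-valued polynomials on $\C^{N+1}$, with $P_j(Z,\bar Z)$ homogeneous of bidegree $(d_j,d_j)$, $d_j\ge1$, and let $M\subset\PP^N$ be their zero set. We call this complete intersection \emph{nonsingular} if the differentials of the $P_j(Z,W)$ are linearly independent along their common zero set in $\PP^N\times\PP^N$. We call it \emph{primitive} if, for generic $[Z]\in\PP^N$, no other point has the same Segre variety $\{[W]:P_j(Z,W)=0\text{ for all }j\}$.

\begin{Thm}\label{t:proj}
Let $M,M'\subset\PP^N$ be primitive nonsingular complete intersections. Every germ of a biholomorphism sending a germ of $M$ onto a germ of $M'$ is a projective transformation. For any $N$, $c$ and $d_1,\dots,d_c$, the two hypotheses hold for all $(P_1,\dots,P_c)$ outside a proper real-algebraic subset.
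\end{Thm}

The case $c=d_1=1$ is the theorem of Poincar\'e and Tanaka.

Both results come from a field attached to any germ of a real-analytic generic submanifold. Consider all identities
\begin{equation}\label{e:rel}
a_1\overline{b_1}+\dots+a_s\overline{b_s}=0\quad\text{on }M
\end{equation}
between germs $a_j,b_j$ of meromorphic functions at $p$. There is a smallest field of such germs, containing $\C$, with the property that all identities \eqref{e:rel} are generated by identities between its elements (Lemma~\ref{l:def}). We call it the \emph{reflection field} and denote it by $\cK=\cK(M,p)$. It is plainly a biholomorphic invariant. It contains the field $\cI=\cI(M,p)$ generated over $\C$ by the meromorphic germs that are real on $M$. Let $Z$ denote the coordinates of $\C^N$.

\begin{Thm}\label{t:finite}
Let $(M,p)\subset\C^N$ be any germ of a real-algebraic generic submanifold. Then $\cK$ is finitely generated over $\cI$, and $\cK(Z)$ is a finite extension of $\cI(Z)$. If $M$ is holomorphically nondegenerate, $\cK(Z)$ is also a finite extension of $\cK$.
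\end{Thm}

In the minimal case $\cI=\C$, and $X$ will be a variety with function field $\cK$. For the deformations studied in \cite{LM}, $\cI$ is the field of meromorphic germs in the parameter. A biholomorphism between deformations therefore consists, at the level of reflection fields, of a change of parameter and a birational map of varieties over $\cI$. Theorem~\ref{t:main} itself fails without minimality, since $M\times\R$ admits every change of the real variable. We do not address the existence of algebraic equivalences between nowhere minimal manifolds.

Let us describe the proof. By Cramer's rule, the generators of $\cK$ are rational expressions in the coordinates and in the derivatives of conjugates of elements of $\cK$. Iterating along chains of Segre varieties places all of $\cK$ in a single extension of bounded degree. Ratios of this kind and their iteration are used in \cite{BER,Me,MMZ,LM,Mi} to prove algebraicity of one map at a time. Here we apply them to the field of definition of all relations at once. The idea that connecting chains bound the degree of coverings goes back to Campana \cite{Cam}, and chains of rational curves are used for birational extension by Hwang and Mok \cite{HM}. A second pass through the chains bounds the degrees of the automorphisms, in the spirit of \cite{Za}, and Weil's regularization theorem makes them biregular.

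Section~\ref{s:prelim} fixes the notation. Theorem~\ref{t:finite} is proved in Section~\ref{s:key} and Theorem~\ref{t:main} in Section~\ref{s:main}. Section~\ref{s:rat} gives a criterion for $\cK$ to consist of rational functions, from which Theorem~\ref{t:proj} is deduced in Section~\ref{s:proj}. For background on CR geometry we refer to \cite{BERbook}.

\section{Preliminaries and notation}\label{s:prelim}

\subsection{Complexification}
We allow the ambient space to be any smooth irreducible quasi-projective complex variety $X_1$ of dimension $N$, and write $X_2$ for its complex conjugate. Let $M\subset X_1$ be a connected real-algebraic generic submanifold of CR dimension $n$. The Zariski closure $\cM\subset X_1\times X_2$ of $\{(x,\bar x):x\in M\}$ is irreducible of dimension $N+n$. The fibers of the projections $\pi_i\colon\cM\to X_i$ are the Segre varieties.

Let $\cU$ be the set of smooth points of the normalization of $\cM$ at which both $\pi_1$ and $\pi_2$ are submersions. Let $\cU^\circ\subset\cU$ be the set where the vector fields tangent to the fibers of $\pi_1$ or of $\pi_2$, with their iterated brackets, span the tangent space. Both sets are Zariski open, hence connected. The map $(x,y)\mapsto(\bar y,\bar x)$ induces an antiholomorphic involution of $\cU$ exchanging the projections, so all our statements are symmetric in the indices $1$ and $2$.

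The local complexification of $M$ at $p$ is a smooth branch of $\cM$. It determines a point $m_p\in\cU$ depending continuously on $p$, and $M$ is minimal at $p$ if and only if $m_p\in\cU^\circ$.

\subsection{Meromorphic germs and derivations}
For $m\in\cU$, let $F=F(m)$ be the field of meromorphic germs on $\cU$ at $m$, and let $F_i=F_i(m)$ be that of $X_i$ at $\pi_i(m)$. We identify $F_i$ with the subfield of $F$ annihilated by the vector fields tangent to the fibers of $\pi_i$. Let $R\subset F$ and $R_i\subset F_i$ be the fields of rational functions, and put $I=F_1\cap F_2$. If $\cU^\circ\ne\emptyset$, then $I=\C$. For $m=m_p$, restriction to $M$ identifies $F_2$ with the conjugate of $F_1$, and $I$ with $\cI(M,p)$.

All derivations are $\C$-linear. Derivations of $R$ are rational vector fields, so they act on $F$. If $y_1,\dots,y_N$ is a transcendence basis of $R_i$, then
\begin{equation}\label{e:chain}
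Db=\sum_l D(y_l)\,\frac{\partial b}{\partial y_l}\qquad(b\in F_i).
\end{equation}
We fix a basis $D_1,\dots,D_n$ of the derivations of $R$ that vanish on $R_1$. Their field of constants in $F$ is $F_1$. For a word $J$ in the letters $1,\dots,n$, let $D^J$ be the corresponding product. We recall the Wronskian criterion.

\begin{Lem}\label{l:wronski}
Let $\Omega$ be a field with derivations $D_1,\dots,D_n$. Elements $b_1,\dots,b_s\in\Omega$ are linearly independent over the constants if and only if the matrix $(D^Jb_l)_{|J|<s,\,1\le l\le s}$ has rank $s$.
\end{Lem}

\begin{proof}
The rank condition clearly implies independence. Conversely, assume independence and let
\[
A_r=\Big\{u\in\Omega^s:\sum_lu_lD^Jb_l=0\text{ for }|J|\le r\Big\}.
\]
Then $\dim A_0=s-1$ and $D_iA_{r+1}\subset A_r$. If $A_r=A_{r+1}$, this space is stable under all $D_i$. Its reduced echelon basis then consists of constant vectors, so it is zero. Hence $A_{s-1}=0$.
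\end{proof}

\subsection{Segre chains}
A \emph{chain of length $k$} is a sequence $(m_1,\dots,m_k)\in\cU^k$ with $\pi_2(m_j)=\pi_2(m_{j+1})$ for odd $j$ and $\pi_1(m_j)=\pi_1(m_{j+1})$ for even $j$. Its vertices are
\[
x_0=\pi_1(m_1),\quad x_1=\pi_2(m_1),\quad x_2=\pi_1(m_2),\quad\dots,\quad x_k,
\]
so that $x_{j-1}$ and $x_j$ are the two projections of $m_j$. The chains form a smooth variety, on which all the maps $m_j$ and $x_j$ are submersions. Let $\cC_k$ be the connected component containing the constant chains $(m,\dots,m)$. We write $\Lambda$ for its field of rational functions and, given $m$, we write $\Phi\supset\Lambda$ for its field of meromorphic germs at $(m,\dots,m)$.

\section{A key finiteness property}\label{s:key}

\subsection{The reflection field and statement of the property}
Fix $m\in\cU$, and let $\fp$ be the kernel of the multiplication map $F_1\otimes F_2\to F$. Tensor products are over $\C$. An identity
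\begin{equation}\label{e:red}
b_0=a_1b_1+\dots+a_sb_s\qquad(a_l\in F_1,\ b_l\in F_2)
\end{equation}
is \emph{reduced} if $b_1,\dots,b_s$ are linearly independent over $F_1$. We regard it as an element of $\fp$. Let $K_1=K_1(m)$ be the field generated over $\C$ by the coefficients $a_l$ of all reduced identities, and define $K_2$ symmetrically. Taking $s=1$ and $b_1=1$ shows that $I\subset K_i$. Put $\fq=\fp\cap(K_1\otimes K_2)$.

\begin{Lem}\label{l:def}
\begin{enumerate}
\item[(a)] A field $K$ with $\C\subset K\subset F_1$ contains $K_1$ if and only if $\fp$ is spanned over $F_1$ by $\fp\cap(K\otimes F_2)$.
\item[(b)] If $(e_\alpha)$ is a basis of $F_1$ over $K_1$ and $(f_\beta)$ is a basis of $F_2$ over $K_2$, then $\fp=\bigoplus_{\alpha,\beta}(e_\alpha\otimes f_\beta)\fq$.
\item[(c)] $K_1$ is generated by the coefficients of those reduced identities in which all $b_l$ lie in $K_2$.
\end{enumerate}
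\end{Lem}

\begin{proof}
(a) Let $\sum u_l\otimes b_l\in\fp$. Choose a maximal $F_1$-independent subfamily of the $b_l$, and express the remaining $b_l$ through it. This writes the given element as an $F_1$-linear combination of reduced identities, and proves one implication. For the other, let $\phi\colon F_1\to K$ be a $K$-linear projection. The hypothesis implies that $\phi\otimes\mathrm{id}$ maps $\fp$ into itself. Applied to a reduced identity, it gives $b_0=\sum\phi(a_l)b_l$. Hence $a_l=\phi(a_l)\in K$.

(b) By (a), $\fp=\bigoplus_\alpha e_\alpha\big(\fp\cap(K_1\otimes F_2)\big)$, and symmetrically for the second factor. Write an element of $\fp$ as $\sum(e_\alpha\otimes f_\beta)r_{\alpha\beta}$ with $r_{\alpha\beta}\in K_1\otimes K_2$. The first decomposition gives $\sum_\beta(1\otimes f_\beta)r_{\alpha\beta}\in\fp$ for each $\alpha$. The second then gives $r_{\alpha\beta}\in\fp$.

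(c) Let $K$ be the field generated by these coefficients. As in (a), $\fq$ lies in the $F_1$-span of the identities in question. By (b), their multiples by elements of $F_2$ span $\fp$ over $F_1$. These multiples lie in $K\otimes F_2$, so $K_1\subset K$ by (a).
\end{proof}

In particular $K_1(m_p)$ is the field $\cK(M,p)$ of the introduction, and $K_2(m_p)$ is its conjugate.

Let $E_i$ be the smallest subfield of $F_i$ that contains $K_iR_i$ and is stable under the derivations of $R_i$. The main result of this section is the following.

\begin{Pro}\label{p:key}
For every $m\in\cU$ and $i=1,2$, the field $E_i$ is a finite extension of $IR_i$.
\end{Pro}

\subsection{One reflection}

\begin{Lem}\label{l:one}
We have $RE_1=RE_2$.
\end{Lem}

\begin{proof}
By \eqref{e:chain}, $RE_2$ is stable under all derivations of $R$. Consider a reduced identity \eqref{e:red} with all $b_l\in K_2$. Applying the operators $D^J$ gives
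\[
D^Jb_0=\sum_l a_lD^Jb_l .
\]
By Lemma~\ref{l:wronski} and Cramer's rule, the $a_l$ belong to $RE_2$. Lemma~\ref{l:def}(c) now gives $K_1R_1\subset F_1\cap RE_2$. Every derivation of $R_1$ extends to $R$, so the field $F_1\cap RE_2$ is stable under the derivations of $R_1$. It therefore contains $E_1$. The opposite inclusion follows by symmetry.
\end{proof}

\subsection{The two ends of a long chain}

\begin{Lem}\label{l:disjoint}
Let $k$ be even and sufficiently large. For every $m\in\cU$, the maps $x_0^*,x_k^*\colon F_1\to\Phi$ agree on $I$, and their images are linearly disjoint over the image of $I$.
\end{Lem}

\begin{proof}
An element of $I$ takes the same value at consecutive vertices, which gives the first claim.

Let $r_k$ be the generic rank of $x_k$ on the fibers of $x_0$ in $\cC_k$. A fiber of $m_1$ lies in a fiber of $x_0$, and it consists of chains of length $k-1$ issuing from $x_1$. By conjugation, the generic rank of $x_k$ on the fibers of $m_1$ is $r_{k-1}$. Thus $r_{k-1}\le r_k\le N$, and we may assume that $r_{k-1}=r_k$.

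Take a minimal linear relation over $x_0^*F_1$ among elements of $x_k^*F_1$. It has the form
\begin{equation}\label{e:minrel}
x_k^*b_0=\sum_{l=1}^s(x_0^*a_l)(x_k^*b_l),\qquad a_l,b_l\in F_1,
\end{equation}
with $x_k^*b_1,\dots,x_k^*b_s$ independent over $x_0^*F_1$. It suffices to show that $a_l\in I$.

Apply Lemma~\ref{l:wronski} to vector fields spanning the tangent spaces of the fibers of $x_0$. It shows that, for a generic chain $\xi$ near $(m,\dots,m)$, the functions $x_k^*b_1,\dots,x_k^*b_s$ are linearly independent over $\C$ on the germ at $\xi$ of the fiber of $x_0$. Since $r_{k-1}=r_k$, the rank theorem shows that the germs at $\xi$ of the fibers of $x_0$ and of $m_1$ have the same image under $x_k$. So these functions are also independent on the fiber of $m_1$.

Now let $D$ be a holomorphic vector field near $m$ tangent to the fibers of $\pi_2$. It induces a vector field on $\cC_k$ that moves $m_1$ and fixes $m_2,\dots,m_k$. Applying it to \eqref{e:minrel}, we get
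\[
\sum_l m_1^*(Da_l)\,x_k^*b_l=0 .
\]
The coefficients are constant on the fibers of $m_1$, so $Da_l=0$. As $D$ is arbitrary, $a_l\in F_1\cap F_2=I$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}
Take $k$ as in Lemma~\ref{l:disjoint}. Pulling back Lemma~\ref{l:one} by $m_1,\dots,m_k$ in turn, we obtain
\begin{equation}\label{e:iterate}
\Lambda\cdot x_0^*E_1=\Lambda\cdot x_1^*E_2=\dots=\Lambda\cdot x_k^*E_1 .
\end{equation}
Let $\Lambda'=x_0^*R_1\cdot x_k^*R_1$. Choose a transcendence basis $t=(t_1,\dots,t_e)$ of $\Lambda$ over $\Lambda'$, and put $\nu=[\Lambda:\Lambda'(t)]$. Define
\[
T=x_0^*F_1\cdot x_k^*R_1,\qquad T'=x_0^*F_1\cdot x_k^*E_1 .
\]
By \eqref{e:iterate}, $T'(t)$ is contained in $\Lambda\cdot x_0^*F_1$, and the latter field has degree at most $\nu$ over $T(t)$.

The derivations $\partial/\partial t_j$ of $\Lambda$ over $\Lambda'$ are rational vector fields tangent to the fibers of both $x_0$ and $x_k$. They annihilate $T'$, so $t_1,\dots,t_e$ are algebraically independent over $T'$. Consequently
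\[
[T':T]=[T'(t):T(t)]\le\nu .
\]
By Lemma~\ref{l:disjoint}, elements of $E_1$ that are linearly independent over $IR_1$ have pullbacks under $x_k$ that are linearly independent over $T$. Hence $[E_1:IR_1]\le\nu$. The case $i=2$ is symmetric. \qed

\subsection{Proof of Theorem~\ref{t:finite}}
Take $m=m_p$. We have $IR_1\subset K_1R_1\subset E_1$, so $K_1R_1$ is finite over $IR_1$. Since $E_1$ is finitely generated over $I$, so is its subfield $K_1$.

Suppose that $K_1R_1=K_1(Z)$ is not finite over $K_1$. Then it has a nonzero derivation $\delta$ over $K_1$, and
\[
V=\sum_l\delta(Z_l)\frac{\partial}{\partial Z_l}
\]
is a nonzero germ of a meromorphic vector field. By Lemma~\ref{l:def}(b), $\delta\otimes\mathrm{id}$ preserves $\fp\cap(K_1R_1\otimes F_2)$. This ideal contains every polynomial $\rho(Z,\zeta)$ vanishing on $\cM$, so $V\rho$ vanishes on the local complexification of $M$. Thus $V$ is tangent to it at its generic points. After clearing denominators we obtain a nonzero holomorphic vector field tangent to $M$, and $M$ is holomorphically degenerate. \qed

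\section{Proof of Theorem~\ref{t:main}}\label{s:main}

From now on we assume that $\cU^\circ\ne\emptyset$. Then $I=\C$, and $E_i=K_iR_i$ is a finite extension of $R_i$.

\subsection{Continuation of the reflection field}
Fix $m\in\cU$. Let $Y_i\to X_i$ be the normalization of $X_i$ in $E_i$, and let $W\to\cU$ be the normalization of $\cU$ in the field $RE_1=RE_2$. Because $\pi_i$ is a submersion, the fiber product $\cU\times_{X_i}Y_i$ is normal. It is the normalization of $\cU$ in the algebra $R\otimes_{R_i}E_i$, of which $RE_i$ is a factor. Therefore
\begin{equation}\label{e:W}
W\text{ is a connected component of }\cU\times_{X_i}Y_i\quad\text{for }i=1\text{ and for }i=2 .
\end{equation}

\begin{Pro}\label{p:cont}
Let $m\in\cU^\circ$. The elements of $K_1(m)$ and $K_2(m)$ continue meromorphically along every path in $\cU^\circ$, with finitely many branches. Continuation along a path from $m$ to $m'$ gives isomorphisms $K_i(m)\to K_i(m')$, which carry $\fq(m)$ onto $\fq(m')$.
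\end{Pro}

\begin{proof}
Let $\Delta\subset\cU$ be the branch locus of $W$, a proper algebraic subset. Locally $\cU$ is a product $U\times V$, with $V$ a ball and $\pi_i$ the projection to $U$. By \eqref{e:W}, the covering $W$ is locally the product of a branched covering of $U$ with $V$. So $\Delta$ is locally a union of fibers of $\pi_i$, for both values of $i$. The vector fields tangent to these fibers are then tangent to $\Delta$, and so are their brackets. It follows that $\Delta\cap\cU^\circ=\emptyset$.

Thus $W$ is a finite unramified covering over $\cU^\circ$. The inclusion $RE_1\subset F(m)$ is the restriction of rational functions on $W$ to one sheet. These functions continue along the path, and we obtain an embedding $\tau\colon RE_1\to F(m')$ that commutes with the derivations of $R$. In particular $\tau(E_i)\subset F_i(m')$.

By Lemma~\ref{l:wronski}, $\tau$ sends a reduced identity with $b_l\in K_2(m)$ to a reduced identity at $m'$. Lemma~\ref{l:def}(c) gives $\tau K_1(m)\subset K_1(m')$, and the same holds for $K_2$. The reversed path gives equality. The statement about $\fq$ holds because $\tau$ is injective.
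\end{proof}

\subsection{Construction of the model}
Let $(M,p)$ be as in Theorem~\ref{t:main}, and take $m=m_p$. By Theorem~\ref{t:finite}, $\cK=K_1$ is a finitely generated field of algebraic germs, of transcendence degree $N$. Choose a projective manifold $X$ with function field $\cK$. The inclusion $\cK\subset F_1$ defines an algebraic meromorphic germ $\kappa\colon(\C^N,p)\dashrightarrow X$ of generic rank $N$.

Let $\cS\subset X\times\bar X$ be the Zariski closure of the image of the local complexification of $M$ under $\kappa\times\bar\kappa$. It is the irreducible variety defined by $\fq$. It has dimension $N+n$, since the field $K_1K_2$ and the field $R$ have the same algebraic closure. Let $S$ be the set of $x\in X$ such that $(x,\bar x)$ is a smooth point of $\cS$ lying in the set $\cU^\circ$ attached to $\cS$. At every point $q\in M$ near $p$ outside a proper real-analytic subset, $\kappa$ is a local biholomorphism from $(M,q)$ onto $(S,\kappa(q))$. Thus $(X,S)$ is a model.

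Every open piece of $S$ is Zariski dense in $\cS$. Hence a birational map $g$ is an equivalence of two such models if and only if $g\times\bar g$ maps $\cS$ birationally onto $\cS'$. Equivalently, $g^*\colon\cK'\to\cK$ is an isomorphism that carries $\fq'$ onto $\fq$.

Statement (iii) now follows from Proposition~\ref{p:cont}.

We next prove (ii). If $h$ sends $(M,p)$ onto $(M',p')$, then $h^*$ carries $\fp'$ onto $\fp$. So it carries $\cK'$ onto $\cK$ and $\fq'$ onto $\fq$, and this defines $g$. Conversely, suppose that $\kappa'\circ h=g\circ\kappa$ for an equivalence $g$. Then $h^*$ carries $\fq'$ onto $\fq$, and therefore $\fp'$ onto $\fp$ by Lemma~\ref{l:def}(b). The polynomials defining $M'$ near $p'$ belong to $\fp'$, so $h(M)\subset M'$. Both manifolds have the dimension of $S$, and (ii) follows.

For (i), we first show that
\begin{equation}\label{e:self}
\cK(S,x)=\C(X)\qquad\text{for every }x\in S .
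\end{equation}
Take $q$ near $p$ as above. By Proposition~\ref{p:cont}, $\cK(M,q)=\kappa^*\C(X)$. Biholomorphic invariance gives \eqref{e:self} at $x=\kappa(q)$. Now apply Proposition~\ref{p:cont} to $\cS$. Its set $\cU^\circ$ is connected even if $S$ is not, so $K_1=\C(X)$ and $K_2=\C(\bar X)$ at all of its points. This proves \eqref{e:self}.

By \eqref{e:self}, every local biholomorphism between germs of $S$ is the germ of an element of the group $G$ of birational self-equivalences of $(X,S)$. It remains to choose $X$ so that $G$ acts biregularly.

\subsection{Regularization}

\begin{Lem}\label{l:bounded}
For each $f\in\C(X)$ there is a finite-dimensional subspace $V\subset\C(X)$ such that every $g^*f$, $g\in G$, is a quotient of two elements of $V$.
\end{Lem}

\begin{proof}
We apply the notation of Sections~\ref{s:prelim} and \ref{s:key} to $\cS$, at a point $m\in\cU^\circ$. Thus $K_i=R_i$. Each $g\in G$ induces an automorphism $g^*$ of $R$ preserving $R_1$ and $R_2$. Take $k$ as in Lemma~\ref{l:disjoint}, and put $\Lambda_0=x_0^*R_1$.

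Call a subset of $\Lambda$ \emph{bounded} if its elements are quotients of elements of one finite-dimensional $\Lambda_0$-subspace. Finite unions, sums, products and quotients of bounded sets are bounded. So is the image of a bounded set under a derivation $D$ of $\Lambda$. Indeed, by \eqref{e:chain}, $D$ maps the $\Lambda_0$-span of $v_1,\dots,v_r$ into the $\Lambda_0$-span of the finitely many elements $Dv_i$ and $v_iD(x_0^*y_l)$.

We claim that, for every rational function $f$ on the target of $x_j$, the set $\{x_j^*g^*f:g\in G\}$ is bounded. This is clear for $j=0$. Assume it for $j-1$, and suppose that $j$ is even; the odd case is symmetric. By Lemma~\ref{l:def}(c), $R_1$ is generated by finitely many coefficients of reduced identities $b_0=\sum a_lb_l$ with $b_l\in R_2$. It suffices to treat $f=a_l$.

The constants of $D_1,\dots,D_n$ in $R$ form the algebraic closure of $R_1$ in $R$, and $g^*$ preserves this field. So $g^*b_1,\dots,g^*b_s$ are linearly independent over it. Apply Lemma~\ref{l:wronski} and Cramer's rule to the identity $g^*b_0=\sum g^*a_l\,g^*b_l$. Each $g^*a_l$ is then a quotient of two $s\times s$ minors of the matrix
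\[
\big(D^Jg^*b_l\big)_{|J|<s,\ 0\le l\le s}.
\]
Pull back by $m_j$, and extend the $D_i$ to derivations of $\Lambda$. The entries of the matrix become fixed derivatives of the elements $x_{j-1}^*g^*b_l$, which range over bounded sets. There are finitely many choices of minors, so the claim follows.

Finally take $j=k$, and let $T=\Lambda_0\cdot x_k^*R_1$. By Lemma~\ref{l:disjoint}, $T$ is the fraction field of $\Lambda_0\otimes R_1$. Each $u=x_k^*g^*f$ lies in $T$ and satisfies $v=uv'$, with $v$ and $v'\ne0$ in a fixed finite-dimensional $\Lambda_0$-subspace of $\Lambda$. Expand $v$ and $v'$ in a basis of $\Lambda$ over $T$. This shows that $u$ is a quotient of two elements of a fixed finite-dimensional $\Lambda_0$-subspace of $T$. After clearing denominators, that subspace lies in $\Lambda_0\otimes V$ for some finite-dimensional $V\subset R_1$. Expanding in a $\C$-basis of $\Lambda_0$ now shows that $g^*f$ is a quotient of two elements of $V$.
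\end{proof}

We use Weil's regularization theorem in the following form.

\begin{Thm}[{\cite{Weil}; see \cite{HZ} and \cite[\S2]{Can}}]\label{t:weil}
Let $G$ be a group of birational transformations of a complex projective variety $X$, whose degrees with respect to a fixed polarization are bounded. Then a birational map from $X$ to a projective manifold conjugates $G$ to a group of automorphisms.
\end{Thm}

Embed $X$ in a projective space and apply Lemma~\ref{l:bounded} to the affine coordinate functions. It shows that the elements of $G$ are given by homogeneous polynomials of bounded degree, so Theorem~\ref{t:weil} applies. The resulting manifold again has function field $\cK$, and we take it as $X$ in the construction above. Then $G$ acts by automorphisms. These preserve $\cS$, and hence $S$. This proves (i) and completes the proof of Theorem~\ref{t:main}. \qed

\section{Manifolds with rational reflection field}\label{s:rat}

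The following criterion is in the spirit of Webster's birationality argument \cite{We}. As in the introduction, we call $\cM$ \emph{primitive} if, for generic $x\in X_1$, no other point has the same Segre variety $\pi_2(\pi_1^{-1}(x))$.

\begin{Pro}\label{p:rat}
Let $X_1$ be $\C^N$ or $\PP^N$, and assume that $\cU^\circ\ne\emptyset$. Suppose that
\begin{enumerate}
\item[(a)] the generic fiber of $\pi_1\colon\cM\to X_1$ is irreducible;
\item[(b)] for every irreducible hypersurface $B\subset X_1$, the preimage of $B$ in $\cU$ dominates $X_2$.
\end{enumerate}
Then $K_i(m)\subset R_i$ for all $m\in\cU$. If $\cM$ is primitive, then $K_i(m)=R_i$.
\end{Pro}

\begin{proof}
Let $\Delta\subset\cU$ be an irreducible component of the preimage of $B$ that dominates $X_2$. It also dominates $B$, because $\pi_1$ is a submersion on $\cU$. The covering $Y_2\to X_2$ is generically unramified. By \eqref{e:W} with $i=2$, the covering $W$ is therefore unramified over the generic point of $\Delta$.

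By (a), $R_1$ is algebraically closed in $R$. So $R\otimes_{R_1}E_1$ is a field, and $W$ is the whole of $\cU\times_{X_1}Y_1$. It follows that $Y_1\to X_1$ is unramified over the generic point of $B$. As $B$ is arbitrary, the branch locus of $Y_1$ has codimension at least two. Its complement in $X_1$ is simply connected, so $E_1=R_1$. By symmetry $E_2=R_2$.

By Lemma~\ref{l:def}(b), the ideal of $\cM$ in $R_1\otimes R_2$ is now generated by finitely many elements of $K_1\otimes K_2$. These define $\cM$ on a product of Zariski open sets. Hence the generic Segre variety depends only on the values at $x$ of a finite set of generators of $K_1$. If $\cM$ is primitive, the rational map given by these generators is generically injective. It is then birational onto its image, and $K_1=R_1$.
\end{proof}

As a first application, we determine the reflection field of polynomial graphs.

\begin{Cor}
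Let $M=\{(z,w)\in\C^n\times\C^c:\operatorname{Im}w=P(z,\bar z)\}$, where $P=\sum_\beta P_\beta(z)\bar z^\beta$ is an $\R^c$-valued polynomial. Assume that $M$ is minimal at some point. Then, for every $p\in M$, the field $\cK(M,p)$ is generated by the components of $w-2iP_0(z)$ and of the $P_\beta(z)$, $\beta\ne0$.
\end{Cor}

\begin{proof}
In coordinates $(z,w,\chi,\tau)$, the complexification is
\begin{equation}\label{e:graph}
\tau=w-2i\sum_\beta P_\beta(z)\chi^\beta .
\end{equation}
Here $\cU=\cM$, and all fibers of both projections are affine spaces. In particular (a) holds.

Suppose that (b) fails for $B$. Then the irreducible hypersurface $\Delta=\pi_1^{-1}(B)$ is also the preimage of a hypersurface under $\pi_2$. It is a union of fibers of both projections, so it is a component of $\cU\setminus\cU^\circ$. The connected group of translations $(w,\tau)\mapsto(w+t,\tau+t)$ preserves $\cU^\circ$, and hence preserves $\Delta$. Thus $B=B_0\times\C^c$. Such a hypersurface meets every Segre variety, which contradicts the failure of (b).

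By Proposition~\ref{p:rat} and Lemma~\ref{l:def}(b), the equations \eqref{e:graph} generate $\fp$. They are reduced identities, and the conclusion follows from Lemma~\ref{l:def}(a).
\end{proof}

When the listed polynomials generate $\C(z,w)$, all local equivalences between such manifolds are birational. For nondegenerate quadrics this is Tumanov's theorem \cite{Tu}.

\section{Proof of Theorem~\ref{t:proj}}\label{s:proj}

Let $M$ be a nonempty nonsingular complete intersection, and put $n=N-c\ge1$ and $\delta=d_1+\dots+d_c$. We identify $X_1$ and $X_2$ with $\PP^N$. The variety $\cM=\{P_1=\dots=P_c=0\}\subset X_1\times X_2$ is smooth. It is connected, being a positive-dimensional intersection of ample divisors. Its normal bundle
\[
\cN=\bigoplus_j\cO(d_j,d_j)|_{\cM}
\]
is ample. For $y\in X_2$, we regard $Q_y=\pi_2^{-1}(y)$ as a subvariety of $X_1$. For generic $y$ it is a smooth complete intersection of dimension $n$, hence irreducible. The same holds for the generic fiber of $\pi_1$.

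The next lemma adapts the proof of Zak's theorem on tangencies \cite{Zak}.

\begin{Lem}\label{l:zak}
The critical set of $\pi_1\colon\cM\to X_1$ has dimension at most $N-1$.
\end{Lem}

\begin{proof}
Consider the bundle of lines in $\cN^*\subset T^*X_1\oplus T^*X_2$. The dual of its tautological line bundle is ample. Let $C$ be the closed subvariety of those lines that are contained in $T^*X_1$. The critical set of $\pi_1$ is the image of $C$ in $\cM$.

The natural map from $C$ to the bundle of lines in $T^*X_1$ is compatible with the tautological bundles. By ampleness it contracts no curve, so it is finite. Let $C_0$ be an irreducible component of $C$, and let $A$ be its image in $X_1$. At a generic point $(x,y,[\xi])$ of $C_0$ we have $T_xA\subset d\pi_1(T_{(x,y)}\cM)$, so $\xi$ vanishes on $T_xA$. Thus $C_0$ maps finitely into the projectivized conormal variety of $A$, which has dimension at most $N-1$.
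\end{proof}

By Lemma~\ref{l:zak} and generic smoothness, $Q_y\subset\cU$ for generic $y$. The natural map $T_yX_2\to\cN_{(x,y)}$ is therefore surjective for every $x\in Q_y$. Its kernel is the tangent space at $y$ of the Segre variety of $x$. We obtain a morphism
\[
\gamma_y\colon Q_y\to\operatorname{Gr}(n,T_yX_2),
\]
under which the universal quotient bundle pulls back to $\bigoplus_j\cO(d_j)$. The Pl\"ucker line bundle pulls back to $\cO(\delta)$, so $\gamma_y$ is finite.

\begin{Lem}\label{l:ci}
We have $\cU^\circ\ne\emptyset$. If $M$ is primitive, then $\cK(M,p)=\C(\PP^N)$ at every point $p$ where $M$ is generic.
\end{Lem}

\begin{proof}
Suppose that $\cU^\circ$ is empty. By the Frobenius theorem, near a generic point $(x_0,y)$ of $\cM$ there is a holomorphic function with nonzero differential that is constant on the fibers of both projections. Write it as $u\circ\pi_2$. The covector $du(y)\ne0$ vanishes on $\gamma_y(x)$ for all $x\in Q_y$ near $x_0$, and hence for all $x\in Q_y$. It then defines a nonzero homomorphism $\bigoplus_j\cO(d_j)\to\cO$ on $Q_y$, which is impossible.

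Since $n\ge1$, each $Q_y$ meets every hypersurface of $\PP^N$. As the generic $Q_y$ lies in $\cU$, condition (b) of Proposition~\ref{p:rat} holds. Condition (a) was noted above, so that proposition applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:proj}]
Let $h$ send a germ of $M$ onto a germ of $M'$. Moving the base point, we may assume that both germs are generic. By Lemma~\ref{l:ci}, $h$ is the germ of a birational map $g$ of $\PP^N$, and $g\times\bar g$ maps $\cM$ birationally onto $\cM'$.

Let $y$ be generic and put $y'=\bar g(y)$. Then $g$ restricts to a birational map $g_y\colon Q_y\dashrightarrow Q'_{y'}$. If we identify the tangent spaces at $y$ and $y'$ by $d\bar g$, we have
\[
\gamma'_{y'}\circ g_y=\gamma_y .
\]
Both Gauss maps are finite, and both varieties are smooth. They are therefore normalizations of the same subvariety of the Grassmannian in the same field. So $g_y$ is an isomorphism, and
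\begin{equation}\label{e:degree}
g_y^*\cO(\delta')\cong\cO(\delta).
\end{equation}

Let $g$ be given by forms of degree $e$ without common factor. Their common zero set has codimension at least two in $X_1$. Its preimage in $\cU$ also has codimension at least two, and so meets the generic $Q_y$ in codimension at least two. Consequently $g_y^*\cO(1)\cong\cO(e)$, and \eqref{e:degree} gives $e\delta'=\delta$. In the same way $e'\delta=\delta'$, where $e'$ is the degree of $g^{-1}$. Thus $e=1$, and $g$ is a projective transformation.

It remains to see that the hypotheses are generic. Real-valued tuples are Zariski dense in the space of all complex tuples $P$ of the given bidegrees, so we may argue in that space. Nonsingularity is generic by Bertini's theorem. If $c=1$, a nonsingular $P_1$ is primitive whenever its matrix of coefficients is invertible, since $Z\mapsto P_1(Z,\cdot)$ is then a Veronese embedding.

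Let $c\ge2$. For distinct points $x,x'\in\PP^N$, the tuples $P(x,\cdot)$ and $P(x',\cdot)$ can be prescribed independently. The zero set of $P(x,\cdot)$ has dimension at least $n$, so it imposes at least $n+1$ conditions on forms of each positive degree. Hence the triples $(x,x',P)$ with $x\ne x'$ and equal Segre varieties form a set of codimension at least $c(n+1)\ge N+1$. For generic $P$, the corresponding pairs $(x,x')$ form a set of dimension at most $N-1$. Such a $P$ is primitive.
\end{proof}

\begin{Rem}
Primitivity cannot be dropped. Let $M$ be a nonsingular complete intersection, and let $\phi$ be an endomorphism of $\PP^N$ of degree greater than one. By Kleiman's transversality theorem, $(A\circ\phi)^{-1}(M)$ is again nonsingular for a generic projective transformation $A$. At its generic points it is equivalent to $M$ through the nonlinear map $A\circ\phi$.
\end{Rem}

\end{document}
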